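\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\px}{\partial_x}
\newcommand{\pt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\ep}{\epsilon}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\Q}{\mathcal Q}
\newcommand{\N}{\mathcal N}
\newcommand{\Rm}{\mathcal R}
\newcommand{\X}{\mathbf X}
\newcommand{\tX}{\widetilde X}
\newcommand{\ta}{\widetilde a}
\newcommand{\norm}[1]{\|#1\|}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[The fifth-order KdV equations in $H^{-1}$]{Solutions of the fifth-order KdV equations in $H^{-1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the initial value problem on the line for
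\[
\pt u=\px^5u+c_1\px u\,\px^2u+c_2u\,\px^3u+c_3u^2\px u
\]
with arbitrary real coefficients. We prove a priori bounds in $H^s(\R)$, and local existence of solutions, for every $s\ge-1$. The exponent $-1$ had been reached only through complete integrability. We use no conservation law and no defocusing condition.

The proof combines an implicit change of unknown with an interaction Morawetz estimate carrying two derivatives, which remains true for waves that do not disperse.

If $c_1\ne3c_2$, the bounds fail for every $s<-1$. In particular, $H^{-1}$ is the optimal Sobolev space for the fifth-order equation of the KdV hierarchy.
\end{abstract}

\subjclass[2020]{35Q53}
\keywords{fifth-order KdV equation, a priori bounds, weak solutions, normal forms, interaction Morawetz estimates}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns real-valued solutions of
\begin{equation}\label{eq}
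\begin{cases}
\pt u=\px^5u+c_1\px u\,\px^2u+c_2u\,\px^3u+c_3u^2\px u,\qquad x,t\in\R,\\
u(0,x)=u_0(x),
\end{cases}
\end{equation}
where $c_1,c_2,c_3\in\R$. The nonlinearity can be written as
\begin{equation}\label{div}
\N(u)=\px\Big(\frac{c_2}2\px^2(u^2)+\frac{c_1-3c_2}2(\px u)^2+\frac{c_3}3u^3\Big).
\end{equation}
The equation is invariant under the reflection $u(-t,-x)$ and under the scaling $\kappa^2u(\kappa^5t,\kappa x)$, for which $s=-3/2$ is critical. The choice $(c_1,c_2,c_3)=(-20,-10,30)$ gives the integrable equation
\begin{equation}\label{lax}
\pt u=\px^5u-20\px u\,\px^2u-10u\,\px^3u+30u^2\px u
\end{equation}
of the KdV hierarchy. For general coefficients, even the $L^2$ norm is not conserved.

Local well-posedness of \eqref{eq} in $H^s(\R)$ was established by Ponce \cite{Po} for $s\ge4$ and by Kwon \cite{Kw} for $s>5/2$. Guo, Kwak and Kwon \cite{GKK} and Kenig and Pilod \cite{KP} reached $s\ge2$, and obtained a priori bounds for $s\ge5/4$. For general coefficients we know of no later published improvement in this scale of spaces. Picard iteration is ruled out by low-high interactions \cite{Pi}. It can be restored by changing the space \cite{Gr,Ka}, but Kato \cite{Ka} showed that even with weights at low frequency the flow is generically not $C^3$ below $s=-1/4$.

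The integrable theory goes much lower. Killip and Visan \cite{KV} solved \eqref{lax} in $L^2$, and Bringmann, Killip and Visan \cite{BKV} solved it in $H^{-1}$, which they expected to be optimal. Their a priori bounds come from the perturbation determinant \cite{KVZ}, which is no longer conserved once a coefficient is moved. We show that the bounds themselves survive, for all coefficients.

\begin{theorem}\label{main}
Let $c_1,c_2,c_3\in\R$. There is $c>0$ such that the following holds for $R>0$ and $T=c(1+R)^{-10}$.

(a) If $u_0\in H^\infty$ and $\norm{u_0}_{H^{-1}}\le R$, then \eqref{eq} has a unique solution $u\in C([-T,T];H^\infty)$, and for every $s\ge-1$
\begin{equation}\label{apriori}
\sup_{|t|\le T}\norm{u(t)}_{H^s}\le C(s,R)\norm{u_0}_{H^s}.
\end{equation}

(b) If $s\ge-1$, $u_0\in H^s$ and $\norm{u_0}_{H^{-1}}\le R$, then \eqref{eq}, in the form \eqref{div}, has a distributional solution
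\[
u\in C_{\rm weak}([-T,T];H^s)\cap L^2([-T,T];H^1_{\rm loc}).
\]
It is a limit of smooth solutions and satisfies \eqref{apriori}.

(c) Suppose $c_1\ne3c_2$, and let $0<\tau\le1$. There are smooth solutions $u^L$ on $[0,1]$ and a Schwartz function $\varphi$ such that, as $L\to\infty$,
\[
\norm{u^L(0)}_{H^s}\to0\quad\text{for all }s<-1,\qquad \liminf\sup_{0\le t\le\tau}|\langle u^L(t),\varphi\rangle|>0 .
\]
If $-3/2<s<-1$, then for every $\eta>0$ there is a smooth solution with $\norm{u(0)}_{H^s}<\eta$ and $\norm{u(t)}_{H^s}>1/\eta$ for some $0<t<\eta$.
\end{theorem}

Thus the a priori bound of \cite{GKK,KP} is lowered from $5/4$ to the optimal exponent $-1$. We do not prove uniqueness or continuous dependence for the solutions in (b), and our results are local in time.

There are three points in the proof. First, a wave of high frequency and unit $H^{-1}$ norm creates a low frequency wave of unit size, which travels along with it. This is the cause of (c), and it destroys the usual bilinear estimates. We remove it by an implicit change of unknown $u=v+\B(v,v)$. This is a paradifferential normal form in the sense of Shatah \cite{Sh}, modelled on the Miura map.

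Second, below $s=-1/4$ the self-interaction of a high frequency wave is not perturbative. We impose no sign condition on it, so we must allow for envelope solitons, which do not disperse. Let $w_N=N^{-1}P_Nv$, and let $w_N^\pm$ be its positive and negative frequency parts. We control
\begin{equation}\label{idea}
\norm{\px^2\big(w_N^+(t,x)\,w_K^-(t,x+h)\big)}_{L^2_{t,x}},\qquad K\le N,\quad h\in\R .
\end{equation}
With exactly two derivatives, this quantity has unit size both for transversal linear waves and for a packet of unit width that keeps its shape. We estimate it by an interaction Morawetz functional whose symbol vanishes to third order when the two frequencies coincide.

Third, the reflection symmetry makes the symbol of every error term in the energy estimate odd. Such a symbol vanishes on the configurations that describe a single packet. The gain from this cancellation is just what is needed at $s=-1$.

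The use of density-flux identities with normal form corrections, interaction Morawetz estimates, and bilinear norms that are uniform in a translation is due to Ifrim and Tataru \cite{IT1,IT4}; see \cite{PV} for an earlier form of the Morawetz estimate. Ifrim, Martinez and Tataru \cite{IMT} have taken this method to low regularity for defocusing Schr\"odinger equations. Without a defocusing condition, it controls cubic Schr\"odinger flows with data of size $\delta$ for times $\delta^{-8}$ \cite{IT2}. After rescaling to unit frequency our problem requires times $\delta^{-10}$, and this is the reason for the two derivatives in \eqref{idea}.

A priori bounds below the semilinear threshold go back to Christ, Colliander and Tao \cite{CCT} and Koch and Tataru \cite{KT}. For the KdV equation, Liu \cite{Liu} reached $s=-4/5$, and Buckmaster and Koch \cite{BK} reached $s=-1$ with the exact Miura map. The mechanism in (c) is the one found by Molinet \cite{Mo} for KdV.

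Parts (a) and (c) have the following immediate consequences. The second confirms the expectation of \cite{BKV}.

\begin{corollary}
(a) If a smooth solution of \eqref{eq} has maximal time of existence $T^*<\infty$, then $1+\norm{u(t)}_{H^{-1}}\gtrsim(T^*-t)^{-1/10}$.

(b) The flow of \eqref{lax} has no continuous extension from a neighborhood of $0$ in $H^s$ to $C([0,\tau];H^s)$, for any $s<-1$ and $\tau>0$.
\end{corollary}

Section \ref{s2} introduces the new unknown and the norms. Section \ref{s3} contains the multilinear estimates and the equation for $v$. The energy estimates and the bilinear estimates occupy Sections \ref{s4} and \ref{s5}. Theorem \ref{main} is proved in Section \ref{s6}, except for a compactness argument placed in the appendix.

\section{Notations and Definitions}\label{s2}

The letters $K,M,N,\lambda$ denote dyadic numbers $\ge1$. Fix an even smooth function $\psi$ equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $\psi_{\le N}=\psi(\cdot/N)$, $\psi_1=\psi$, and $\psi_N=\psi_{\le N}-\psi_{\le N/2}$ for $N\ge2$. The corresponding projections are $f_{\le N}=P_{\le N}f$ and $f_N=P_Nf$, and $P_{>N}=1-P_{\le N}$. We write $f^h=f(\cdot+h)$ for spatial translates.

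Space-time norms and integrals $\iint$ are over $[0,T]\times\R$, where $0<T\le1$. An \emph{average of mass $A$} of a family of functions is an integral of that family against a measure of total variation $O(A)$. When no mass is mentioned, $A=1$.

A \emph{weight} is a sequence with $\omega_1=1$ and $\omega_N\le\omega_{2N}\le2^\gamma\omega_N$. We set
\[
\norm f_\omega^2=\sum_N\omega_NN^{-2}\norm{f_N}_{L^2}^2 ,
\]
so that $\omega_N=N^{2s+2}$ gives the $H^s$ norm. Implicit constants may depend on $c_1,c_2,c_3,\gamma$, but not on $T$, the solution, or the parameter $\ep$ below.

For a symbol $\sigma$ on $\R^n$ let
\[
\sigma[f_1,\dots,f_n](x)=(2\pi)^{-n}\int e^{ix\Sigma}\sigma(\xi)\prod\widehat f_i(\xi_i)\,d\xi,\qquad \Sigma=\xi_1+\dots+\xi_n .
\]
The words even and odd refer to $\xi\mapsto-\xi$. Let $\Gamma_n=\{\Sigma=0\}$ and $\Omega_n=\xi_1^5+\dots+\xi_n^5$. On $\Gamma_3$ and $\Gamma_4$ respectively,
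\begin{equation}\label{res}
\Omega_3=\tfrac52\xi_1\xi_2\xi_3|\xi|^2,\qquad \Omega_4=\tfrac52(\xi_1+\xi_2)(\xi_1+\xi_3)(\xi_1+\xi_4)|\xi|^2 .
\end{equation}

The quadratic part of $\N(u)$ is $\px m[u,u]$, where $m=-\frac{c_2}2(\xi_1+\xi_2)^2-\frac{c_1-3c_2}2\xi_1\xi_2$. Let $\B$ be the bilinear operator with the real even symbol
\begin{equation}\label{Bdef}
-\frac{\theta(\xi_1,\xi_2)\,m(\xi_1,\xi_2)}{5\xi_1\xi_2(\xi_1^2+\xi_1\xi_2+\xi_2^2)},\qquad
\theta=\sum_{\substack{K,K'\ge2\\2^{-6}\le K/K'\le2^6}}\psi_K(\xi_1)\psi_{K'}(\xi_2).
\end{equation}
The pair $(K,K')$ contributes to $\B(f,g)$ an average of mass $K^{-2}$ of products $f_K^hg_{K'}^{h'}$. By the inequalities of Bernstein and Cauchy--Schwarz,
\begin{equation}\label{Best}
\norm{P_N\B(f,g)}_{L^2_x}\les N^{1/2}\omega_N^{-1/2}\norm f_{H^{-1}}\norm g_\omega .
\end{equation}
Hence $\norm{\B(f,g)}_\omega\les\norm f_{H^{-1}}\norm g_\omega$. If $u$ is small in $H^{-1}$, the contraction principle gives a unique small $v$, real-valued and depending analytically on $u$, such that
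\begin{equation}\label{uv}
u=v+z,\qquad z=\B(v,v).
\end{equation}
By \eqref{Best}, $\B(v,\cdot)$ gains a quarter of a derivative. Thus $v\in C^1([0,T];H^\infty)$ when $u$ is a smooth solution, and $\norm v_\omega\sim\norm u_\omega$ when $\norm u_{H^{-1}}$ is small in terms of $\gamma$. Let $z^M$ be the contribution to $z$ of the pairs with $\max(K,K')=M$, and put $u^{\le M}=v_{\le M}+\sum_{K\le M}z^K$.

Set $w_N=N^{-1}v_N$. For $N\ge2$ let $w_N^\pm$ be its positive and negative frequency parts, and let $w_1^\pm=w_1$. Given $\ep>0$, define
\[
a_N=\norm{w_N}_{L^\infty_tL^2_x},\qquad b_N=\max_{K\le N}\sup_h\norm{\px^2\big(w_N^+(w_K^-)^h\big)}_{L^2},\qquad X_N=a_N+\ep^{-1}b_N .
\]
In Sections \ref{s3}--\ref{s5}, $u\in C([0,T];H^\infty)$ is a solution, $\ep$ is small in terms of $\gamma$, and we assume
\begin{equation}\label{boot}
\sum_NX_N^2\le\ep^2 .
\end{equation}
A tilde denotes a sum over comparable indices, as in $\tX_N=\sum_{M\sim N}X_M$. The range of this sum may increase finitely many times. Put
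\[
\X^2=\sum_N\omega_NX_N^2,\qquad Y_N^2=\tX_N^2+N^{-1/2}\omega_N^{-1}\X^2 ,
\]
so that $\sum_N\omega_NY_N^2\les\X^2$.

A \emph{factor} of scale $M$ is a function $M^{-1}\alpha(D/M)v^h$, with $\alpha$ in a bounded subset of $C_c^\infty(\R)$. It is a sum over $K\les M$ of averages of mass $K/M$ of translates of $w_K$. A factor is \emph{high} if its frequencies satisfy $|\xi|\gtrsim M$. Two factors form a \emph{transversal pair} if their frequencies satisfy $|\xi|-|\xi'|\gtrsim M$. A \emph{null pair} is the product of a high factor with positive frequencies and a high factor with negative frequencies.

A \emph{form} of scale $M$, degree $n$ and size $A$ is an expression $\sigma[v^{h_1},\dots,v^{h_n}]$, where $A^{-1}M^n\sigma(M\xi)$ lies in a bounded subset of $C_c^\infty(\R^n\setminus\{0\})$. It is an average of mass $A$ of products of $n$ factors. When all $h_i$ vanish we may take $\sigma$ symmetric, and we use one letter for the form and its symbol.

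We shall often \emph{localize at $p\in\R^n$}. This means that we use a partition of unity to restrict the symbol to a sufficiently small cube centered at $Mp$. Finitely many cubes suffice, by compactness. After localization, the $i$-th factor is high if $p_i\ne0$, and two factors are transversal if $|p_i|>|p_j|$.

\section{Multilinear estimates}\label{s3}

We first bound products of factors.

\begin{lemma}\label{factors}
Let $g,g',g_i$ be factors of scale $M$.

(a) We have $\norm g_{L^\infty_tL^2_x}+\norm g_{L^8_tL^\infty_x}+M^{-1/2}\norm g_{L^\infty}\les\ep$. If $g_1$ is high, then
\begin{equation}\label{prod}
\norm{g_1\cdots g_n}_{L^2}\les M^{(n-5)_+/2}\ep^{n-1}\tX_M .
\end{equation}

(b) If $(g,g')$ is a transversal pair, then
\begin{equation}\label{trans}
\norm{gg'}_{L^2}\les M^{-2}\ep\tX_M .
\end{equation}
This also holds for $g'=w_K^h$ if $g$ is high and has frequencies $|\xi|\ge4K$.

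(c) If $f$ is a null pair and $2\le q\le\infty$, then
\begin{equation}\label{null}
\norm{P_\lambda f}_{L^q_tL^2_x}\les\lambda^{\frac12-\frac5q}\ep\tX_M .
\end{equation}
Moreover $\norm{\px f}_{L^2}+\norm f_{L^4_tL^\infty_x}\les\ep\tX_M$ and $\norm{g\,\px f}_{L^2}\les\ep^2\tX_M$.
\end{lemma}

\begin{proof}
A null pair is an average of products of translates of $w_N^+$ and $w_K^-$ with $N,K\sim M$. Hence $\norm{\px^2f}_{L^2}+\norm f_{L^\infty_tL^1_x}\les\ep\tX_M$. Since $T\le1$, this gives \eqref{null} for $q=2$ and $q=\infty$, and the other cases follow by interpolation. Summing in $\lambda$, we bound $\px f$ in $L^2$ and in $L^{8/3}_tL^2_x$, and $f$ in $L^4_tL^\infty_x$, by $\ep\tX_M$.

The choice $f=|w_N^+|^2$ gives $\norm{w_N}_{L^8_tL^\infty_x}\les\ep$ for $N\ge2$. For $N=1$ this is Bernstein's inequality. The first claim in (a) follows, and H\"older's inequality completes (c). For \eqref{prod}, put $g_1$ in $L^\infty_tL^2_x$, up to four factors in $L^8_tL^\infty_x$, and the others in $L^\infty$.

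For (b), split $g$ and $g'$ into dyadic pieces and by the sign of the frequency. Conjugating one piece does not change the modulus of the product, so we may assume that the pieces come from $w_N^+$ and $w_K^-$. Their product has frequencies of size $\sim M$. Its norm is therefore comparable to $M^{-2}$ times that of its second derivative. The sum over $K$ converges because of the masses $K/M$.
\end{proof}

\begin{lemma}\label{forms}
Let $f$ be a form of scale $M$, degree $n$ and size $1$, localized at $p\in\Gamma_n\setminus\{0\}$. Put $e=\ep^{n-2}\tX_M^2$.

(a) We always have $\norm f_{L^1}\les M^{(n-10)_+/2}e$.

(b) If $n\ge3$ and the $|p_i|$ are not all equal, then $\norm f_{L^1}\les M^{-2+(n-7)_+/2}e$. This applies in particular when $n$ is odd.

(c) If $n=5$ and no four of the $|p_i|$ are equal, then $\norm f_{L^1}\les M^{-7/2}e$.

(d) If $p$ is a permutation of $(k,k,-k,-k,0)$ and the symbol vanishes on the line $\R p$, then $|\iint f|\les M^{-3}e$.

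(e) Let $n=6$, with all $|p_i|$ equal. If the symbol vanishes on $\R p$, then $\norm f_{L^1}\les M^{-1}e$. If it vanishes there to second order, then $|\iint f|\les M^{-2}e$.
\end{lemma}

\begin{proof}
At least two $p_i$ are nonzero. For (a), divide the factors into two nearly equal groups, each containing a high factor, and use \eqref{prod}.

In (b) there is a transversal pair whose complement contains a high factor. Indeed, if some $p_i$ vanishes we use it in the pair, and otherwise all factors are high. Now apply \eqref{trans} and \eqref{prod}. In (c) there are two disjoint transversal pairs, and the last factor goes in $L^\infty$.

Let $\ell$ range over the linear forms $\xi_i+\xi_j$ with $p_i=-p_j\ne0$. They span the annihilator of $\R p$, in $\Gamma_5$ in case (d) and in $\R^n$ when all $|p_i|$ are equal. A symbol vanishing on $\R p$ is thus a sum of symbols of the same class multiplied by $\ell/M$. Multiplication by $\ell$ differentiates a null pair $f_1$.

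In (d) only the values on $\Gamma_5$ matter, and the three remaining factors consist of a transversal pair and one more factor $g$. We use \eqref{trans} and the bound on $g\,\px f_1$. For the first claim in (e), use the bound on $\px f_1$ together with \eqref{prod}.

For the second claim in (e), we meet products $M^{-2}\ell\ell'$. Write
\[
\ell\ell'=\sum_\lambda\ell\psi_\lambda(\ell)\,\ell'\psi_{\le\lambda}(\ell')+\sum_{\lambda\ge2}\ell'\psi_\lambda(\ell')\,\ell\psi_{\le\lambda/2}(\ell).
\]
The multiplier $\ell'\psi_{\le\lambda}(\ell')$ acts as an average of mass $\lambda$ of translations of two of the factors. So each summand is controlled by $\lambda^2\sup|\iint(P_\lambda f_1)f_2f_3|$, where the $f_i$ are null pairs. For $\lambda\ge32$ the product $P_{\le\lambda/16}f_2\cdot P_{\le\lambda/16}f_3$ does not contribute. In the remaining products, put the member with high frequency in $L^4_tL^2_x$ and the other in $L^4_tL^\infty_x$. By Lemma \ref{factors}(c), the summand is $O(\lambda^{-3/4}\ep^3\tX_M^3)$. The same bound is immediate for $\lambda<32$, and it is summable.
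\end{proof}

We now describe the expressions that occur in the equation for $v$. For large $M$, put
\[
y^M=\sum_{K\le2^{-10}M}z^K .
\]
Each $z^K$ is an average of products of two translates of functions $w_{K'}$ with $K/64\le K'\le K$. Putting one of them in $L^\infty$, we see that $M^{-1}|y^M|$ is bounded by an average of the functions $|w_K^h|$ with $K\le2^{-10}M$. So $M^{-1}y^M$ can serve as a factor that is not high in Lemma \ref{factors}(a), and as the second member in \eqref{trans}.

A \emph{term} of scale $M$ and degree $n$ is an expression $\sigma[v,V_2,\dots,V_n]$ with the following properties. Each $V_i$ is $v$ or $y^M$. The symbol is odd, is that of a form of scale $M$ and size $M^{7-n}$, and is supported in $|\xi_1|\ge M/2$. The term is \emph{regular} if $y^M$ does not occur.

The next lemma controls the low frequency output of a term.

\begin{lemma}[high-high $\Rightarrow$ low]\label{low}
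Let $H$ be a term of scale $M$ and degree $3\le n\le6$. There is $c'>0$, independent of $M$, such that for $K,N\le c'M$
\[
\sup_h\norm{w_K^h\,P_{\le N}H}_{L^1}\les\ep^2\tX_M^2 .
\]
\end{lemma}

\begin{proof}
The function $P_{\le N}H$ is an average of translates of $P_{\le2c'M}H$. By taking $c'$ small, we may restrict the symbol to a small neighborhood of $\Gamma_n$, and assume that \eqref{trans} applies to $w_K^h$ and each high factor below.

If $y^M$ occurs, then besides $\xi_1$ another frequency of $v$ has size at least $M/12$. Pair these two factors with $w_K^h$ and $M^{-1}y^M$, and put the others in $L^\infty$. We obtain
\begin{equation}\label{twopairs}
M^{7-n}M^{-4}M^{(n-3)/2}\ep^2\tX_M^2\le\ep^2\tX_M^2 .
\end{equation}

If $H$ is regular, symmetrize and localize at $p\in\Gamma_n\setminus\{0\}$. When $n\ge5$, pair $w_K^h$ with one high factor and apply \eqref{prod} to the rest. The resulting power is $M^{5-n}\le1$. When $n=3$ or $4$ and the $|p_i|$ are not all equal, there is a transversal pair and a further high factor. Pairing the latter with $w_K^h$, we obtain \eqref{twopairs} again.

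It remains to treat $n=4$ with all $|p_i|$ equal. Then $-p$ is a permutation of $p$, so the odd symmetric symbol vanishes on $\R p$. As in the proof of Lemma \ref{forms}, $H$ is an average of mass $M^2$ of products $gg'\px f$, with $g,g'$ high and $f$ a null pair. Finally,
\[
M^2\norm{w_K^hg}_{L^2}\norm{g'\px f}_{L^2}\les\ep^3\tX_M^2.\qedhere
\]
\end{proof}

\begin{proposition}\label{equation}
There is a constant $M_0$ such that
\begin{equation}\label{veq}
\pt v-\px^5v=\sum_{M>M_0}H_M+\Rm,\qquad \sup_N\omega_N\norm{P_N\Rm}_{L^1}\les(T+\ep)\X^2 .
\end{equation}
Here $H_M$ is a finite sum of terms of scale $M$ and degrees $2,\dots,6$. Its part of degree two is
\[
\Q_M+2\px m[v_M,y^M],\qquad \Q_M=2\px m[v_M,v_{\le M/128}],
\]
which has frequencies $\sim M$. The decomposition does not depend on $\omega$.
\end{proposition}

\begin{proof}
Let $F=\pt v-\px^5v$ and $\T f=2\B(v,f)$. Recall that $\xi_1^5+\xi_2^5-\Sigma^5=-5\xi_1\xi_2\Sigma(\xi_1^2+\xi_1\xi_2+\xi_2^2)$. Applying $\pt-\px^5$ to \eqref{uv} gives
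\[
F+\T F=\N(u)-\px(\theta m)[v,v]=\sum_ME_M .
\]
Here $E_M$ is $\N(u^{\le M})-\N(u^{\le M/2})$ minus the part of $\px(\theta m)[v,v]$ with $\max(K,K')=M$, and $u^{\le1/2}=0$.

For large $M$, substitute $u^{\le M}=v_{\le M}+y^M+\sum_{2^{-10}M<K\le M}z^K$, and likewise for $u^{\le M/2}$. Every resulting product contains $v_M$, either directly or inside $z^M$. The symbols in $\N$ are odd and that of $\B$ is even. Thus $E_M=\sum_{n=2}^6E_{n,M}$, where $E_{n,M}$ is a sum of terms of degree $n$, and $E_{2,M}$ is the expression in the statement.

Define successively
\[
H_{2,M}=E_{2,M},\qquad H_{n+1,M}=E_{n+1,M}-\T P_{>\eta_nM}H_{n,M}\quad(2\le n\le5),
\]
and let $H_M=\sum_{n=2}^6H_{n,M}$. The constants $\eta_2,\dots,\eta_6$ are small powers of two, and $\eta_n$ is chosen after $H_{n,M}$. The operator $\T P_{>\eta_nM}$ adds a high factor and lowers the size by a factor $M$. So $H_{n,M}$ is a sum of terms of degree $n$. The remainder in \eqref{veq} solves
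\[
(1+\T)\Rm=\sum_{M\le M_0}E_M-\sum_{M>M_0}\Big(\T P_{>\eta_6M}H_{6,M}+\sum_{n=2}^6\T P_{\le\eta_nM}H_{n,M}\Big).
\]

The first sum has bounded frequencies and $L^1$ norm $O(T\X^2)$. The expression $\T P_{>\eta_6M}H_{6,M}$ has degree seven, size $1$ and two high factors, so \eqref{prod} bounds its $L^1$ norm by $\ep^5\tX_M^2$. Next, $P_{\le\eta_2M}H_{2,M}=0$. For $n\ge3$ and small $\eta_n$, Lemma \ref{low} gives
\[
\norm{\T P_{\le\eta_nM}H_{n,M}}_{L^1}\les\sum_KK^{-1}\ep^2\tX_M^2\les\ep^2\tX_M^2 .
\]
All these expressions have frequencies $\les M$. Hence the right side is $O((T+\ep)\X^2)$ in the norm $\sup_N\omega_N\norm{P_N\cdot}_{L^1}$.

Finally,
\[
\norm{P_N\T f}_{L^1}\les\ep\sum_{K\gtrsim N}K^{-1/2}\norm{f_K}_{L^1},
\]
so $\T$ is a contraction in this norm. It is also a contraction on the larger space $L^1_tH^{-1}$, to which $\Rm$ belongs. The Neumann series gives \eqref{veq}.
\end{proof}

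\section{Energy estimates}\label{s4}

In this section we attach a density, a flux and an integrable source to each frequency-localized quadratic expression.

\begin{proposition}\label{density}
Let $\sigma$ be a symmetric even symbol supported in $(\operatorname{supp}\psi_N)^2$, with $\sigma(N\xi)$ bounded in $C_c^\infty(\R^2)$. There are $\rho=\rho^2+\rho^3+\rho^4$, a finite sum $j=\sum_{n\ge2}j^n$, and $r$, depending linearly on $\sigma$, such that
\[
\rho^2=N^{-2}\sigma[v,v],\qquad j^2=N^{-2}(\sigma\Omega_2/\Sigma)[v,v],
\]
and
\begin{equation}\label{flux}
\pt\rho=\px j+r,\qquad\norm{\rho^n}_{L^\infty_tL^1_x}\les\ep^{n-2}\ta_N^2,\qquad\norm r_{L^1}\les\ep Y_N^2 .
\end{equation}
If $N$ is at most a certain constant $N_0$, then $\rho=\rho^2$ and $j=j^2$. If $N>N_0$, then $\rho^n$ and $j^n$ are forms of scale $N$, degree $n$, and sizes $N^{2-n}$ and $N^{6-n}$. They have two further properties.

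(i) On the supports of $\rho^3$ and $j^3$, one frequency has modulus at most $N/10$ and the other two have modulus at least $N/3$.

(ii) Suppose that $\sigma$ vanishes to third order at $(k,-k)$, where $k>0$. Then $j^3-5k^4\rho^3$ vanishes at $(k,-k,0)$, and $j^4-5k^4\rho^4$ vanishes to second order at $(k,k,-k,-k)$.
\end{proposition}

\begin{proof}
We write $d\rho^n[f]=n\rho^n[f,v,\dots,v]$. The symbol of $d\rho^n[\px^5v]$ is $i\Omega_n\rho^n$, so $d\rho^2[\px^5v]=\px j^2$. Assume first that $N$ is large.

\emph{Step 1: reduction to forms of scale $N$.} Let $\rho^n$ be any even symmetric form of scale $N$, degree $n\le4$ and size $N^{2-n}$, such that at least two frequencies are $\gtrsim N$ at each point of its support. We claim that $d\rho^n[\pt v-\px^5v]$ is a finite sum of odd forms of scale $N$, degree $d>n$ and size $N^{7-d}$, up to an error $O(\ep Y_N^2)$ in $L^1$. The form of degree $n+1$ is $\sum_{M\sim N}d\rho^n[\Q_M]$.

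We insert \eqref{veq}. The thresholds separating the three ranges of $M$ below are chosen in terms of the support of $\rho^n$.

The part of $\Rm$ with frequencies $\gtrsim N$ contributes at most $N^{-1/2}\ep\,\omega_N^{-1}\X^2$, by putting all the factors in $L^\infty$. The part with frequencies $\ll N$ contributes only when $n\ge3$ and two other factors are high. By \eqref{veq} with $\omega\equiv1$, its norm in $L^1_tL^\infty_x$ is $O(N\ep^2)$. So its contribution is $O(N^{-1}\ep^2\ta_N^2)$.

For $M\gg N$, apply Lemma \ref{low} to $H_M$ and one other factor of $\rho^n$, and put the rest in $L^\infty$. The total is
\[
\les N^{-1}\ep^2\sum_{M\ge N}\tX_M^2\les N^{-1}\ep^2\omega_N^{-1}\X^2 .
\]

For $M\ll N$, again $n\ge3$ and two other factors of $\rho^n$ are high. Pair them with two factors of $H_M$, using \eqref{trans}, and put the rest in $L^\infty$. This gives $M^5N^{-6}\ep^2\tX_N^2$, which is summable in $M$.

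For the finitely many $M\sim N$, we first lower the cutoff in $y^M$ from $2^{-10}M$ to a small multiple of $N$. The finitely many $z^K$ removed in this way produce additional terms of degree at least three, again of size $M^{7-\text{degree}}$ and with odd symbols. The regular terms now give the forms in the claim.

Any other contribution has $d\ge3$ entries and size $N^{7-d}$. One entry is the truncated $y^M$, and two others are high factors, one from $\rho^n$ and one from $H_M$. Expand $N^{-1}y^M$ as $N^{-1}$ times a sum of $O(\log N)$ averages of products $w_K^hw_{K'}^{h'}$ with $K,K'\ll N$. Pairing these two functions with the two high factors gives
\[
N^{7-d}N^{-1}(\log N)N^{-4}N^{(d-3)/2}\ep^2\tX_N^2\les\ep^2\tX_N^2 .
\]
This proves the claim.

\emph{Step 2: the corrections.} Let $r^3$ be the cubic form obtained from $\rho^2$ in Step 1. Once $\rho^3$ is defined, let $r^4$ be the sum of the quartic forms obtained from $\rho^2$ and $\rho^3$. These symbols are odd and symmetric, and vanish near the origin.

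Negation acts as a permutation on $(\xi,-\xi,0)$ and on $(\xi,-\xi,\xi',-\xi')$. Hence $r^n$ vanishes on the zero set in $\Gamma_n$ of each linear factor in \eqref{res}. For $n=3$ these lines meet only at the origin. For $n=4$ the three linear factors are coordinates on $\Gamma_4$. In both cases $r^n/\Omega_n$ is smooth on $\Gamma_n$.

Let $\pi$ be the orthogonal projection onto $\Gamma_n$, and let $C$ be a large constant. Define
\[
\rho^n(\xi)=-\psi(C\Sigma/N)\frac{r^n}{i\Omega_n}(\pi\xi),\qquad j^n=\frac{r^n+i\Omega_n\rho^n}{i\Sigma},\qquad n=3,4 .
\]
These are even forms of the stated sizes, and $d\rho^n[\px^5v]+r^n=\px j^n$. The symbol $\rho^n$ is supported near $\Gamma_n$ and away from the origin, so two of its frequencies are $\gtrsim N$. Therefore Step 1 applies to it, and it obeys the $L^1_x$ bound in \eqref{flux}.

\emph{Step 3: the source.} What remains of $\pt\rho$ is a sum of odd symmetric forms of degree $d\ge5$ and size $N^{7-d}$. The part of such a form supported away from $\Gamma_d$ equals $\px j^d$, with $j^d$ of size $N^{6-d}$.

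For the other part, localize at $p\in\Gamma_d\setminus\{0\}$ and apply Lemma \ref{forms}. Use (b) if $d=5$, and (a) if $d\ge7$. If $d=6$, use (b) unless all $|p_i|$ are equal. In that case $-p$ is a permutation of $p$, the symbol vanishes on $\R p$, and (e) applies. Every piece is $O(\ep^3\tX_N^2)$ in $L^1$. This proves \eqref{flux}.

\emph{Step 4: the two properties.} The symbol $r^3$ is the symmetrization of $2N^{-2}\sigma(\xi_1+\xi_2,\xi_3)\sum_M\Q_M(\xi_1,\xi_2)$. On the support of $\Q_M$, one frequency is at most $1/32$ of the other in modulus. This gives (i) for large $C$. For (ii) we use
\begin{equation}\label{vanish}
i\Sigma\,(j^n-5k^4\rho^n)=r^n+i(\Omega_n-5k^4\Sigma)\rho^n .
\end{equation}

When $n=3$, restrict to the plane $\xi_3=0$. There $r^3$ is a smooth multiple of $\sigma(\xi_1,\xi_2)$, and $\Omega_3-5k^4\Sigma$ vanishes to second order at $(k,-k)$. Thus the right side of \eqref{vanish} vanishes to second order at $(k,-k)$, which gives the first claim.

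When $n=4$, let $p=(k,k,-k,-k)$. The symbol of $d\rho^3[\Q_M]$ vanishes near $p$. The rest of $r^4$ is a sum of smooth multiples of $\sigma(\Sigma-\xi_l,\xi_l)$, so $r^4$ vanishes to third order at $p$. By \eqref{res}, the restriction of $\Omega_4$ to $\Gamma_4$ vanishes there to exactly second order. Hence $\rho^4(p)=0$. Since $\Omega_4-5k^4\Sigma$ vanishes to second order at $p$, the right side of \eqref{vanish} vanishes to third order. This gives the second claim.

Finally, for $N\le N_0$ take $r=d\rho^2[\pt v-\px^5v]$. The contributions of $\Rm$ and of large $M$ are bounded as in Step 1. Those of bounded $M$ are $O(\ep\X^2)$, because $T\le1$.
\end{proof}

Fix a real Schwartz function $\phi$ with $\phi\ge1$ on $[-1,1]$ and $\operatorname{supp}\widehat\phi\subset[-1,1]$. Put
\[
Z_N=N^2\sup_h\norm{\phi^hw_N}_{L^2}.
\]

\begin{corollary}\label{energy}
We have
\begin{equation}\label{en}
a_N^2\le\norm{w_N(0)}_{L^2}^2+C\ep Y_N^2,\qquad\sum_N\omega_NZ_N^2\les\X^2 .
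\end{equation}
\end{corollary}

\begin{proof}
Take $\sigma=\psi_N(\xi_1)\psi_N(\xi_2)$, so that $\rho^2=w_N^2$. Integrating \eqref{flux} gives the first estimate.

For the second, integrate \eqref{flux} against a bounded primitive of $(\phi^h)^2$. This gives $|\iint(\phi^h)^2j|\les Y_N^2$. Let $N$ be large. We have
\[
j^2=5(\px^2w_N)^2-5\px^2\big((\px w_N)^2\big)+\px^4(w_N^2).
\]
The functions $w_N$ and $N^{-2}\px^2w_N$ are averages of translates of each other. So the supremum in $h$ of the contribution of the first summand is comparable to $Z_N^2$. The derivatives of $\phi^2$ are averages of its translates, so the other two summands contribute $O(N^{-2}Z_N^2)$.

For $n\ge3$, only the part of $j^n$ near $\Gamma_n$ contributes, and it has two high factors. Putting the others in $L^\infty$ gives $O(\ep\widetilde Z_N^2)$. Hence $Z_N^2\les Y_N^2+\ep\widetilde Z_N^2$ for large $N$, while $Z_N\les a_N$ for bounded $N$. Multiply by $\omega_N$, sum, and absorb the last term, which is finite because $v$ is smooth.
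\end{proof}

\section{Bilinear estimates}\label{s5}

We now recover the bilinear norms from the densities of Section \ref{s4}.

\begin{proposition}\label{bilinear}
For every $N$,
\begin{equation}\label{bil}
b_N^2\les\ep^2\ta_N^2+\ep^3Y_N^2 .
\end{equation}
\end{proposition}

\begin{proof}
For bounded $N$ this follows from Bernstein's inequality. Let $N$ be large, and fix $K\le N$ and $h\in\R$.

\emph{Step 1: the interaction identity.} Let $(\rho,j,r)$ be given by Proposition \ref{density} at frequency $N$. Let $(\rho',j',r')$ be given by it at frequency $K$, and translated by $h$. Differentiating $\int_{x'<x}\rho(x)\rho'(x')\,dx'dx$ in time, we find
\begin{multline*}
\Big|\iint(\rho j'-j\rho')\Big|\le2\norm\rho_{L^\infty_tL^1_x}\norm{\rho'}_{L^\infty_tL^1_x}\\
+\norm r_{L^1}\norm{\rho'}_{L^\infty_tL^1_x}+\norm{r'}_{L^1}\norm\rho_{L^\infty_tL^1_x}.
\end{multline*}
By \eqref{flux} with $\omega\equiv1$, we have $\norm{\rho'}_{L^\infty_tL^1_x}\les\ep^2$ and $\norm{r'}_{L^1}\les\ep^3$. Therefore
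\begin{equation}\label{mor}
\Big|\iint(\rho j'-j\rho')\Big|\les\ep^2\ta_N^2+\ep^3Y_N^2 .
\end{equation}

\emph{Step 2: the quartic part.} For $\tau,\tau'>0$ let
\[
\alpha(\xi)=\mathbf 1_{\xi>0}\psi_N(\xi)e^{-\tau\xi/N-\tau'\xi^2/N^2},\qquad
\beta(\xi)=\mathbf 1_{\xi>0}\psi_K(\xi)e^{-\tau\xi/N-\tau'\xi^2/N^2}.
\]
When $K=1$, omit the indicator function in $\beta$. Our bounds depend on $\alpha,\beta$ through products of their rescaled $C^m$ norms, and these products decay exponentially in $\tau+\tau'$. So all the bounds can be integrated in $\tau$ and $\tau'$.

For $0\le l\le3$, let $\rho_l,j_l$ correspond to the symmetrization of
\[
\alpha(\xi_1)\alpha(-\xi_2)\Big(\frac{\xi_1-\xi_2}{2N}\Big)^l ,
\]
which is even. Define $\rho_l',j_l'$ in the same way with $\beta$ in place of $\alpha$, and translate them by $h$. Put
\[
Q=\sum_{l=0}^3(-1)^l\binom3l\big(\rho_lj'_{3-l}-j_l\rho'_{3-l}\big).
\]
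Then $\iint Q$ satisfies the bound \eqref{mor}.

In the quartic part $Q^4$, denote the frequencies of the two quadratic expressions by $(\xi_1,-\xi_2)$ and $(\xi_3,-\xi_4)$. After integration in $x$ we have $\xi_1+\xi_3=\xi_2+\xi_4$. Put $S_1=\sum\xi_i>0$ and $S_2=\sum\xi_i^2$. Then $\frac{\xi_3+\xi_4}2-\frac{\xi_1+\xi_2}2=\xi_4-\xi_1$, and \eqref{res} gives
\[
\frac{\xi_3^5-\xi_4^5}{\xi_3-\xi_4}-\frac{\xi_1^5-\xi_2^5}{\xi_1-\xi_2}=\frac54(\xi_4-\xi_1)S_1S_2 .
\]
Let $A=w_N^+$ and $B=(w_K^+)^h$. As an integral against $\widehat A(\xi_1)\overline{\widehat A(\xi_2)}\widehat B(\xi_3)\overline{\widehat B(\xi_4)}$, the quantity $\int Q^4dx$ has the symbol
\[
\frac54(\xi_1-\xi_4)^2(\xi_2-\xi_3)^2\,\frac{S_1S_2}{N^3}\,e^{-\tau S_1/N-\tau'S_2/N^2}.
\]
Consequently
\begin{equation}\label{square}
\int_0^\infty\!\!\int_0^\infty\Big(\iint Q^4\Big)d\tau\,d\tau'=\frac54\norm{\px^2(A\overline B)}_{L^2}^2 .
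\end{equation}
It remains to show that the parts of $Q$ of degree at least five have integral $O(\ep^3\tX_N^2)$.

\emph{Step 3: $K\ll N$.} Such a part is the product of an expression of scale $N$ and degree $n\ge2$ with one of scale $K$ and degree $n'\ge2$, where $n+n'\ge5$. The product of their sizes is at most $N^{6-n}K^{2-n'}$. Only the portion of the first expression near $\Gamma_n$ contributes, and it has two high factors. Pair them with two factors of scale $K$, and put the rest in $L^\infty$. The result is
\[
N^{6-n}K^{2-n'}N^{-4}N^{(n-2)/2}K^{(n'-2)/2}\ep^{n+n'-2}\tX_N^2\les\ep^3\tX_N^2 .
\]

\emph{Step 4: $K\sim N$.} Now each part of degree $d$ is a form of scale $N$ and size $N^{8-d}$. We regard it as a form in $v$ and $v^h$, so that its symbol does not depend on $h$. Localize at $p\in\Gamma_d\setminus\{0\}$ and apply Lemma \ref{forms}. Part (a) handles $d\ge8$, and (b) handles $d=7$. Part (b) also handles $d=6$ unless all $|p_i|$ are equal, and (c) handles $d=5$ unless four $|p_i|$ are equal.

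In the two remaining cases, consider the products in which the primed expression is quadratic. Those in which the unprimed one is quadratic are symmetric. Products of two cubic forms vanish near the remaining points for $d=6$, by Proposition \ref{density}(i).

Let the frequencies of the quadratic expression be $(\zeta,-\zeta')$ with $\zeta,\zeta'>0$, and put $k=(\zeta+\zeta')/2$. By linearity in $\sigma$ and the binomial formula, the symbol of the sum of these products is a smooth multiple of
\begin{equation}\label{diag}
\frac{\zeta^5-\zeta'^5}{\zeta-\zeta'}\,\rho^{d-2}-j^{d-2}.
\end{equation}
Here $\rho,j$ correspond to the symmetrization of $\alpha(\xi_1)\alpha(-\xi_2)N^{-3}\big(k-\frac{\xi_1-\xi_2}2\big)^3$. This symbol vanishes to third order at $(k,-k)$. Note also that the quotient in \eqref{diag} equals $5k^4+O(N^2|\zeta-\zeta'|^2)$.

Let $d=5$, and suppose that four frequencies have equal modulus. By Proposition \ref{density}(i), the fifth is the small frequency of the cubic form. It is an even multiple of the common modulus, so it is zero. Thus $\zeta=\zeta'=k$, and the cubic form is evaluated at a permutation of $(k,-k,0)$. By Proposition \ref{density}(ii), \eqref{diag} vanishes at all such points. So Lemma \ref{forms}(d) applies.

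Let $d=6$, with all $|p_i|$ equal. The frequencies of the quartic form are then near a permutation of $(k,k,-k,-k)$. Their distance from that point, and also $|\zeta-\zeta'|$, are bounded by a multiple of the distance of the six frequencies from $\R p$. By Proposition \ref{density}(ii), \eqref{diag} vanishes to second order on $\R p$. So Lemma \ref{forms}(e) applies.

Every piece is therefore $O(\ep^3\tX_N^2)$. Together with \eqref{mor} and \eqref{square}, this proves \eqref{bil}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s6}

The only result we import is the local theory for smooth data \cite{Po,KP}; the appendix of \cite{KP} treats the cubic term. It states that for $u_0\in H^\infty$, problem \eqref{eq} has a unique solution in $C([-T,T];H^\infty)$, with $T>0$ bounded below in terms of $\norm{u_0}_{H^4}$. By reflection, it is enough to consider positive times.

\begin{proposition}\label{small}
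For each $\gamma$ there are $\delta_0,C_1>0$ with the following property. Let $u$ be a smooth solution on $[0,T]$, where $T\le1$, and let $\norm{u_0}_{H^{-1}}\le\delta\le\delta_0$. Then \eqref{boot} holds with $\ep=C_1\delta$, and for every weight
\begin{equation}\label{final}
\sup_{0\le t\le T}\norm{u(t)}_\omega^2+\X^2+\sum_N\omega_NZ_N^2\les\norm{u_0}_\omega^2 .
\end{equation}
\end{proposition}

\begin{proof}
Assume \eqref{boot} on some interval $[0,T']$. Summing \eqref{en} and \eqref{bil} gives
\[
\sum_N\omega_Na_N^2\les\norm{u_0}_\omega^2+\ep\X^2,\qquad
\ep^{-2}\sum_N\omega_Nb_N^2\les\sum_N\omega_Na_N^2+\ep\X^2 .
\]
Since $v$ is smooth, $\X$ is finite. Hence $\X\les\norm{u_0}_\omega$, with a constant independent of $\ep$, and \eqref{final} follows on $[0,T']$.

Take $\omega\equiv1$ and $C_1$ large. Then \eqref{boot} improves to $\sum X_N^2\le\ep^2/4$, and $u$ stays in the region where $v$ is defined. The quantity $\sum X_N^2$ is continuous in $T'$ and has limit $O(\delta^2)$ as $T'\to0$. A continuity argument finishes the proof.
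\end{proof}

\begin{proof}[Proof of (a)]
For $\kappa\ge1$, the solution $\kappa^{-2}u(\kappa^{-5}t,\kappa^{-1}x)$ has initial $H^{-1}$ norm at most $\kappa^{-1/2}R$. Choose $\kappa=C(1+R)^2$, so that Proposition \ref{small} applies with $\gamma=10$. The weights $\omega_N=1$ and $\omega_N=N^{10}$ bound the $H^{-1}$ and $H^4$ norms. The rescaled solution therefore exists up to time $1$, and $u$ exists up to time $T=\kappa^{-5}$, with $H^{-1}$ norm bounded in terms of $R$.

For general $s\ge-1$, use $\omega_N=N^{2s+2}$ and a larger $\kappa=\kappa(s,R)$. Applying Proposition \ref{small} on finitely many consecutive subintervals of $[0,T]$ gives \eqref{apriori}.
\end{proof}

Part (b) is proved in the appendix.

\begin{proof}[Proof of (c)]
Fix a small $\delta>0$ with $T:=\delta^2\le\tau$. For large dyadic $L$, let $u=u^L$ have the initial value
\[
u_0=\delta L\cos(Lx)\phi(x).
\]
Then $\norm{u_0}_{H^{-1}}\sim\delta$, while $\norm{u_0}_{H^s}\to0$ for $s<-1$. The solution exists on $[0,1]$, and Proposition \ref{small} applies on $[0,T]$ with $\ep\sim\delta$. We take $\varphi=\phi^2$ and $\omega\equiv1$. The $O(\cdot)$ terms below are uniform in $L$.

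First, $\norm{v(0)-u_0}_{H^{-1}}\les\delta^2$, and $\langle u_0,\varphi\rangle=0$. The symbol \eqref{Bdef} equals $(c_1-3c_2)/(10L^2)$ at $(L,-L)$. Hence, as $L\to\infty$,
\begin{align*}
\langle v(0),\varphi\rangle&=-\langle\B(u_0,u_0),\varphi\rangle+O(\delta^3)\\
&=-\frac{c_1-3c_2}{20}\,\delta^2\int\phi^4\,dx+O(\delta^3)+o(1).
\end{align*}

Next we test \eqref{veq} against $\varphi$. The linear term, the remainder, and the terms with bounded $M$ contribute $O(\delta^3)$ over $[0,T]$. In the proof of Lemma \ref{low}, $w_K^h$ enters only through the bound \eqref{trans} for its product with a high factor $g$. We may replace it by $\varphi$, using $\norm{\varphi g}_{L^2}\les M^{-2}\widetilde Z_M$ instead. So the large $M$ contribute at most $C\ep\sum_M\tX_M\widetilde Z_M\les\delta^3$. Therefore
\[
\langle v(t),\varphi\rangle=\langle v(0),\varphi\rangle+O(\delta^3),\qquad0\le t\le T .
\]

Finally, $P_Nu_0=0$ for $N\le L/4$. Thus \eqref{en} gives $\sum_{N\le L/4}a_N^2\les\delta^3$, and
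\[
\frac1T\int_0^T|\langle z(t),\varphi\rangle|\,dt\les\sum_{N\le L/4}a_N^2+\frac1T\sum_{N>L/4}N^{-4}Z_N^2=O(\delta^3)+o(1).
\]
Since $u=v+z$, we conclude that
\[
\frac1T\int_0^T\langle u^L(t),\varphi\rangle\,dt=-\frac{c_1-3c_2}{20}\,\delta^2\int\phi^4\,dx+O(\delta^3)+o(1).
\]
For small $\delta$ this stays away from zero, which proves the first claim.

Let $-3/2<s<-1$ and $\kappa\ge1$. The map $f\mapsto\kappa^2f(\kappa\,\cdot)$ multiplies the $H^s$ norm by a factor between $\kappa^{s+3/2}$ and $\kappa^{3/2}$. The second claim follows by considering $\kappa^2u^L(\kappa^5t,\kappa x)$, and choosing first $\kappa$ and then $L$ large.
\end{proof}

\appendix
\section{}

Here we carry out the passage to the limit.

\begin{proof}[Proof of Theorem \ref{main}(b)]
After the rescaling used in part (a), we may work on $[0,1]$ with data small in $H^{-1}$. Choose a weight with $\omega_{2N}\le2\omega_N$, $\omega_N\to\infty$ and $\norm{u_0}_\omega<\infty$. Let $u_n$ be the smooth solution with initial value $P_{\le2^n}u_0$. These solutions satisfy \eqref{apriori} and \eqref{final} uniformly in $n$.

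Consider the translation-invariant norm
\[
\norm f_S=\sup_h\big(\norm{\phi^hf}_{L^2}+\norm{\phi^h\px f}_{L^2}\big).
\]
For each of our solutions, the functions $\phi^h\px v_N$ are almost orthogonal in $N$, and $\norm{v_N}_S\les Z_N$. Also $\norm{z^N}_S\les N^{-1/2}\widetilde Z_N$, by putting one of the two factors in $L^\infty$. Hence
\[
\norm{u_n-u_n^{\le M}}_S\les\omega_M^{-1/2}+M^{-1/2},
\]
with a constant independent of $n$. The function $u_n^{\le M}$ has frequencies at most $4M$, so
\begin{equation}\label{tail}
\lim_{M\to\infty}\sup_n\norm{P_{>M}u_n}_S=0 .
\end{equation}
In particular, for every bounded interval $I$, the functions $t\mapsto\norm{u_n(t)}_{H^1(I)}^2$ are uniformly integrable.

If $I'$ is a larger interval, Sobolev embedding and interpolation give
\begin{equation}\label{cubic}
\norm f_{L^3(I)}^3\les\norm f_{H^{-1}}^{5/4}\norm f_{H^1(I')}^{7/4}.
\end{equation}
It follows from \eqref{div} that $t\mapsto\langle u_n(t),\chi\rangle$ is equicontinuous for each $\chi\in C_c^\infty$. By the Arzel\`a--Ascoli theorem, a subsequence converges weakly in $H^s$ at every time. The limit $u$ belongs to $C_{\rm weak}([0,1];H^s)$, has initial value $u_0$, and satisfies \eqref{apriori}.

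For fixed $M$, the functions $P_{\le M}u_n$ and their first derivatives in $x$ converge pointwise and boundedly. With \eqref{tail}, this gives $u_n\to u$ in $L^2_tH^1_{\rm loc}$. By \eqref{cubic}, the convergence also holds in $L^3_{\rm loc}$. We can therefore pass to the limit in every term of \eqref{div}.
\end{proof}

\end{document}
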